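# Global well-posedness of the supercooled Stefan problem with kinetic undercooling in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-phase supercooled Stefan problem with linear kinetic undercooling and no surface tension has a unique global weak solution in $\mathbb R^n$, $n\ge2$. The initial undercooling is any bounded nonnegative function. The solution passes through corners and topological changes, keeps an interface of locally finite area, and depends Hölder continuously on the data. We also solve, for $C^{1,1}$ growth laws, the uniqueness problem posed by Cardaliaguet, Ley and Monteillet for polymer crystal growth.

## 1. Introduction

A solid $K(t)\subset\mathbb R^n$ grows into its melt. Let $\chi(\cdot,t)=\mathbf 1_{K(t)}$, let $V$ be the outward normal velocity, and let $\theta$ be the melting temperature minus the temperature. We study
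$$
\partial_t\theta-\Delta\theta=-\kappa\,\partial_t\chi,\qquad V=g(\theta)\ \text{ on }\partial K(t). \tag{1}
$$
The first equation contains the heat equation in both phases and the Stefan condition. The *kinetic undercooling* law is, after scaling, $V=\theta$ with $\kappa>0$. The problem is *supercooled* when $\theta_0\ge0$.

### Previous results

Without a kinetic term, the supercooled problem has global weak solutions in general dimension for suitable data [7], but they are highly non-unique [8]. Kinetic undercooling is a classical regularization. Its global theory in one dimension goes back to Visintin [14] and Xie [16]; see also [1].

In several dimensions, classical solutions of problems with a kinetic condition were studied in [9, 17]. When surface tension is added, there are local classical solutions [6] and global weak solutions [11].

The strongest global result I know for (1) is due to Cardaliaguet, Ley and Monteillet [5], extending the planar result of Su and Burger [12]. They prove existence when $g$ is Lipschitz with $0<A_1\le g\le A_2$, $\theta_0$ is bounded and Lipschitz, and $K_0$ is compact with an interior ball condition. This is a model of polymer crystallization. Two questions remain.

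* The positive lower bound on $g$ excludes the law $V=\theta$. That law degenerates as the latent heat drives $\theta$ towards $0$.
* Even with the lower bound, "uniqueness of the solution is an open problem (even in dimension 2)" [5, after Theorem 1.2]. Uniqueness was known for smooth solutions on a short time interval [10], and for a system with a bounded volume source in place of $\partial_t\chi$ [2].

### Weak solutions

A *speed* is a bounded continuous function $c\ge0$ on $\mathbb R^n\times(0,T]$. A *$c$-path* is a Lipschitz curve with $|\gamma'(s)|\le c(\gamma(s),s)$ a.e.

A *front with speed $c$* is a family $K(t)$, $0\le t\le T$, with $K(0)=K_0$ and closed space-time graph, that obeys Huygens' principle:

* **(F1)** Every $x\in K(t)$ is the endpoint of a $c$-path on $[0,t]$ with $\gamma(s)\in K(s)$ for all $s$.
* **(F2)** If $\gamma$ is a $\lambda c$-path on $[s,t]$ for some $\lambda\in(0,1)$, and $\gamma(s)\in K(s)$, then $\gamma(t)\in K(t)$.

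Fronts are nondecreasing in time. A smoothly expanding domain with normal velocity $c>0$ is a front. So is the *reachable set*, formed by the endpoints of all $c$-paths starting in $K_0$. Section 7 shows that the level-set solutions of [5] also give fronts.

A *weak solution* of (1) on $[0,T]$ is a pair $(\theta,K)$ such that:

* $\theta$ is bounded and continuous on $\mathbb R^n\times(0,T]$, and $\theta(t)\to\theta_0$ in $L^1_{\rm loc}$ as $t\downarrow0$;
* $K$ is a front with speed $g(\theta)$;
* the first equation of (1) holds in distributions.

For kinetic undercooling we take $g(z)=z^+$. We will see that $\theta\ge0$, so that $V=\theta$.

The seed $K_0$ is a nonempty closed set satisfying the following condition for some $C_0$.

**(P)** If $r\le1$ and $B(p_i,R_i)$ are disjoint balls with $R_i\le r$ and $p_i\in\partial K_0\cap B(z,r)$, then $\sum_iR_i^{n-1}\le C_0r^{n-1}$.

By projecting the balls, one sees that (P) holds whenever $\partial K_0$ lies in finitely many Lipschitz graphs. This covers bounded Lipschitz domains, Lipschitz subgraphs and finite sets of point nuclei.

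### Results

Put $\omega(r)=r(1+\log^+(1/r))$.

**Theorem 1.** *Let $n\ge2$, $\kappa>0$ and $g(z)=z^+$. Let $\theta_0$ be measurable with $0\le\theta_0\le M$, and let $K_0$ satisfy (P). For every $T$ there is exactly one weak solution on $[0,T]$. It has the following properties.*

*(i) $0\le\theta\le M$, and $\theta>0$ for $t>0$ unless $\theta_0=0$ a.e. For $0<s\le t\le T$,*
$$
|\theta(x,t)-\theta(y,s)|\le C_T\,s^{-1/2}\big(\omega(|x-y|)+\sqrt{t-s}\big). \tag{R}
$$

*(ii) $\partial_t\chi=\theta\,\mathcal H^{n-1}\llcorner\partial K(t)\,dt$. For every $p>0$ there is $C_p$ such that, for all $x,r,t$,*
$$
\mathcal H^{n-1}(\partial K(t)\cap B(x,r))\le C_p\,r^{n-1}\big(1+(1+t)^p\,r\big).
$$

*(iii) For every convex $\phi\in C^2$,*
$$
\partial_t\big(\phi(\theta)+\kappa\phi'(0)\chi\big)-\Delta\phi(\theta)=-\phi''(\theta)|\nabla\theta|^2-\kappa\big(\phi'(\theta)-\phi'(0)\big)\partial_t\chi\le0 .
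$$

*(iv) Let $(\tilde\theta,\tilde K)$ be any weak solution with $\tilde\theta_0\ge0$. Suppose that, for some $d_0\le1$,*
$$
\|\theta_0-\tilde\theta_0\|_\infty\le d_0,\quad \operatorname{dist}_H(K_0,\tilde K_0)\le d_0,\quad K_0\triangle\tilde K_0\subset\{\operatorname{dist}(\cdot,\partial K_0)\le d_0\}. \tag{2}
$$
*Then $\operatorname{dist}_H(K(t),\tilde K(t))\le Cd_0^{\alpha}$ on $[0,T]$, where $C,\alpha>0$ depend only on $n,\kappa,M,C_0,T$.*

**Theorem 2.** *Under the hypotheses of [5], recalled in Section 7, suppose that $g\in C^{1,1}_{\rm loc}$. Then the solution is unique in the full solution class of [5], in every dimension $n\geq 2$ and for every $\kappa\in\mathbb R$.*

To my knowledge, both global existence and uniqueness in Theorem 1 are new for every $n\ge2$. Theorem 1 does not treat sign-changing $\theta_0$. Theorem 2 does not cover growth laws that are merely Lipschitz.

### Method and credit

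We state the maximum principle $0\le\theta\le M$ using an idea of Cancès, Chainais-Hillairet and Dupouy [4], developed for a one-dimensional corrosion model. A kinetic interface law makes *every* convex function of the unknown a dissipated free energy, once a term for the swept volume is added. An implicit approximation that retains this whole family has an invariant range, and hence bounded interface speeds. Lemma 3 and the scheme of Section 5 carry this idea over to (1).

In several dimensions, bounded speed does not control area, and two further ingredients are needed.

1. We bound the area without any lower bound on the speed. Interior cones come from the near-straightness of optimal paths, as in [5, 12], but we need only control of the *relative* oscillation of the speed. The sign structure of the equation yields this control with a small loss of power. The estimate is in the spirit of Wang's Harnack inequality [15] and of bridge estimates for Schrödinger perturbations [3].

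2. For uniqueness, we compare two fronts along the same curve, run with two different clocks. Only the time integral of $g(\theta)-g(\tilde\theta)$ along that curve then matters. As with Duvaut's transform (see [13]), integration in time removes the derivative from $\partial_t\chi$. We conclude by an Osgood argument, as Yudovich did for the Euler equations [18].

## 2. Entropies and preliminaries

Let $G_h$ be the heat kernel. We often use
$$
|\partial_h^j\nabla^kG_h|\le Ch^{-j-k/2}G_{2h}. \tag{3}
$$

**Lemma 3 (all convex entropies).** *Let $\theta$ be bounded and continuous on $\mathbb R^n\times(0,T]$, with $\theta(t)\to\theta_0$ in $L^1_{\rm loc}$ and $0\le\theta_0\le M$. Suppose $\partial_t\theta-\Delta\theta=-\mu$, where $\mu\ge0$ is a Radon measure vanishing on $\{\theta<0\}$. Then $\nabla\theta\in L^2_{\rm loc}$, and for every convex $\phi\in C^2$,*
$$
(\partial_t-\Delta)\phi(\theta)+\phi'(0)\mu=-\phi''(\theta)|\nabla\theta|^2-(\phi'(\theta)-\phi'(0))\mu\le0 .
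$$
*Moreover, $0\le\theta\le M$.*

*Proof.* Space-time mollifications satisfy
$$
(\partial_t-\Delta)\phi(\theta_\delta)=-\phi''(\theta_\delta)|\nabla\theta_\delta|^2-\phi'(\theta_\delta)\mu_\delta .
$$
The choice $\phi(z)=z^2$ bounds $\nabla\theta_\delta$ in $L^2_{\rm loc}$. Hence $\nabla\theta\in L^2_{\rm loc}$ and $\nabla\theta_\delta\to\nabla\theta$ strongly there. Since $\theta_\delta\to\theta$ locally uniformly, the identity passes to the limit.

Now take $\phi$ vanishing on $[0,M]$ and positive elsewhere. Then $(\partial_t-\Delta)\phi(\theta)\le0$, with zero initial value. Testing with $e^{-\sqrt{1+|x|^2}}$ and applying Gronwall's lemma gives $\phi(\theta)=0$. ∎

By (F1), $\partial_t\chi=0$ on any open set where the speed vanishes. So Lemma 3 applies, with $\mu=\kappa\partial_t\chi$, to every weak solution in Theorem 1.

For a front with speed $c$, define the *arrival time* and the *depth* by
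$$
\tau(x)=\min\{t:x\in K(t)\},\qquad \operatorname{dep}(x,t)=\int_{\tau(x)}^tc(x,s)\,ds\quad(x\in K(t)).
$$
We set $\tau=\infty$ outside $K(T)$. The function $\tau$ is lower semicontinuous. For $t>0$, let $\sigma_t=\mathcal H^{n-1}\llcorner\{\tau=t\}$.

**Lemma 4.** *If $c>0$, then $\partial_t\chi=c\,\sigma_t\,dt$ on $\mathbb R^n\times(0,T)$, and $\sigma_t=\mathcal H^{n-1}\llcorner\partial K(t)$ for a.e. $t$.*

*Proof.* Let $0<\tau(x)<T$ and $c_0=c(x,\tau(x))$. Applying (F2) to segments gives
$$
\tau(y)\le\tau(x)+|y-x|/(c_0-o(1))\qquad(y\to x).
$$
Thus $\tau$ is continuous at $x$. The same argument for pairs of nearby points shows that $\tau$ is locally Lipschitz on the open set $\Omega=\{0<\tau<T\}$.

The path in (F1) reaching $x$ at time $\tau(x)$ satisfies $\tau(\gamma(s))\le s$ and $|\gamma(s)-x|\le(c_0+o(1))(\tau(x)-s)$. Hence $|\nabla\tau(x)|=1/c_0$ at every point of differentiability. By the coarea formula,
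$$
\langle\partial_t\chi,\psi\rangle=\int_\Omega\psi(x,\tau(x))\,dx=\int_0^T\!\!\int\psi\,c\,d\sigma_t\,dt .
$$
For a.e. $t$, the gradient of $\tau$ exists and is nonzero $\sigma_t$-a.e., and such points lie in $\partial K(t)$. Conversely, $\partial K(t)\subset\{\tau=t\}$ by (F2). ∎

**Lemma 5.** *Let $\nu_s$ be a measurable family of measures with $G_h*|\nu_s|\le Ah^{-1/2}$ for $h\le2T$. Then $N(t)=\int_0^tG_{t-s}*\nu_s\,ds$ satisfies $|N|\le2A\sqrt t$ and*
$$
|N(x,t)-N(y,s)|\le C_TA\big(\omega(|x-y|)+\sqrt{|t-s|}\big).
$$
*Consequently $G_t*\theta_0-\kappa N$ satisfies (R) for every bounded $\theta_0$.*

*Proof.* The first bound is immediate. By (3), a spatial increment of size $\delta$ is at most
$$
CA\int_0^T\min(h^{-1/2},\delta/h)\,dh\le C_TA\,\omega(\delta).
$$
A time increment of size $\delta$ is at most
$$
2A\sqrt\delta+CA\int_0^\infty\!\int_h^{h+\delta}v^{-3/2}\,dv\,dh\le CA\sqrt\delta .
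$$
For the last assertion, use $|\nabla G_t*\theta_0|\le Ct^{-1/2}$ and $|\partial_tG_t*\theta_0|\le C/t$. ∎

### Tracks and clocks

A *track* is a 1-Lipschitz map $P:[0,\infty)\to\mathbb R^n$. A *$c$-clock* on $P$ is a Lipschitz solution $a:[0,T]\to[0,\infty)$ of
$$
a'(s)=c(P(a(s)),s).
$$
Clocks exist from every initial value by Carathéodory's theorem, but need not be unique.

**Lemma 6.** *Let $K$ be a front with speed $c$.*

*(a) If $P(0)\in K_0$, there is a $c$-clock with $a(0)=0$ and $P(a(s))\in K(s)$ for all $s$.*

*(b) Let $x\in K(T)$, and let $F$ be closed with $\operatorname{dist}_H(F,K_0)\le d_0$. There are a track $P$ with $P(0)\in F$, a number $L$ with $P\equiv x$ on $[L,\infty)$, and a $c$-clock on $P$ such that*
$$
a(0)\le d_0,\qquad a(t)\ge L+\operatorname{dep}(x,t)\quad\text{for }t\ge\tau(x).
$$

*Proof.* (a) By (F2), the $\lambda c$-clocks starting at $0$ have this property. Take a uniformly convergent subsequence as $\lambda\uparrow1$.

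(b) Take the path $\gamma$ of (F1) on $[0,\tau(x)]$. Precede it by a segment of length at most $d_0$ starting in $F$. Parametrize the resulting curve by arclength on $[0,L]$, and extend it by $x$. Then $\gamma=P\circ\ell$, where
$$
\ell(0)\le d_0,\qquad \ell(\tau(x))=L,\qquad \ell'\le c(P(\ell),s).
$$
Solve $a'=c(P(\max(a,\ell)),s)$ with $a(0)=\ell(0)$. Where $a<\ell$ we have $(\ell-a)'\le0$. So $a\ge\ell$, and $a$ solves the clock equation on $[0,\tau(x)]$. Continue it by $a'=c(x,s)$. ∎

## 3. Geometry of fronts with degenerate speed

Fix $\beta\in(0,1]$ and put $\xi_*=\big((1-2^{-\beta/2})/100\big)^2$. For $\Lambda\ge1$, write $\xi_\rho=\xi_*(\Lambda\rho)^\beta$. Consider the following condition on a speed.

**(H)** For every $x$, every $0<\rho\le1/\Lambda$ and every time interval $I$,
$$
\int_Ic(x,s)\,ds\le\rho\quad\Longrightarrow\quad\int_I\operatorname*{osc}_{\overline B(x,2\rho)}c(\cdot,s)\,ds\le\xi_\rho\,\rho .
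$$

Define the layer of small depth and its neighbourhood:
$$
S_d(t)=\{x\in K(t)\setminus\operatorname{int}K_0:\operatorname{dep}(x,t)\le d\},\qquad U_d(t)=\{\operatorname{dist}(\cdot,S_d(t))\le d\}.
$$
By (F2), a point of positive depth is interior to $K(t)$. Hence $\partial K(t)\subset S_0(t)$. Also $\{\tau=t\}\subset S_0(t)$ for $t>0$, and $S_d(0)=\partial K_0$.

**Proposition 7.** *Assume (P) and (H). For $0<d\le r$, the set $S_d(t)\cap B(z,r)$ can be covered by $C(r/d)^{n-1}(1+\Lambda r)$ balls of radius $d$. Consequently*
$$
\mathcal H^{n-1}(S_0(t)\cap B(z,r))\le Cr^{n-1}(1+\Lambda r), \tag{4}
$$
*and, for all $h>0$ and $d\ge0$,*
$$
G_h*\sigma_t\le C_*(h^{-1/2}+\Lambda),\qquad G_h*\mathbf 1_{U_d(t)}\le C_*d\,(h^{-1/2}+\Lambda). \tag{5}
$$
*The constants depend only on $n$ and $C_0$.*

*Proof.* Let $x,\rho,I$ satisfy the premise of (H). Following a $c$-path on $I$ backwards from the endpoint $x$, we see that it cannot leave $B(x,2\rho)$. Its length on a subinterval $J$ is therefore at most
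$$
\int_Jc(x,s)\,ds+\xi_\rho\rho. \tag{6}
$$

**Step 1: cones.** Suppose $0<\rho_1\le1/\Lambda$ and $\int_0^{\tau(x)}c(x,s)\,ds\ge\rho_1$. We claim there is a unit vector $e(x)$ such that
$$
\operatorname{dep}(x+\rho e',\tau(x))\ge\rho/2\quad\text{if }0<\rho\le\rho_1,\ |e'|=1,\ |e'-e(x)|\le\tfrac14 . \tag{7}
$$

Take the path $\gamma$ of (F1) on $[0,\tau(x)]$. Let $t_\rho$ be the largest time in this interval with $\int_{t_\rho}^{\tau(x)}c(x,s)\,ds=\rho$. Put
$$
y_\rho=\gamma(t_\rho)\in K(t_\rho),\qquad v_\rho=(y_\rho-x)/\rho,\qquad \xi=\xi_\rho .
$$

The function $c^-(s)=\min_{\overline B(x,2\rho)}c(\cdot,s)$ has integral at least $(1-\xi)\rho$ over $[t_\rho,\tau(x)]$. Let $y\in\overline B(x,2\rho)$ with $|y-y_\rho|<(1-\xi)\rho$. Travel straight from $y_\rho$ to $y$ at speed $\lambda c^-$, and let $\lambda\uparrow1$. This gives
$$
\tau(y)<\tau(x),\qquad\operatorname{dep}(y,\tau(x))\ge(1-\xi)\rho-|y-y_\rho|. \tag{8}
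$$
The first inequality fails for $y=x$. Together with (6), this shows $1-\xi\le|v_\rho|\le1+\xi$.

Let $\frac12\le q\le1$, $a=v_\rho$ and $b=qv_{q\rho}$. By (6), $|b|\le q+\xi$ and $|a-b|\le1-q+\xi$. Therefore
$$
|b-qa|^2=(1-q)|b|^2+q|a-b|^2-q(1-q)|a|^2\le6q(1-q)\xi+\xi^2\le2\xi .
$$
Hence $|v_{q\rho}-v_\rho|\le3\sqrt{\xi_\rho}$. Summing over dyadic scales gives $|v_\rho-v_{\rho_1}|\le3/100$ for all $\rho\le\rho_1$.

Set $e(x)=v_{\rho_1}/|v_{\rho_1}|$, so that $|v_\rho-e(x)|\le1/8$. The point $x+\rho e'$ is then within $3\rho/8$ of $y_\rho$, and (8) gives (7).

**Step 2: covering a set with cones.** Let $d\le\rho_1$. Let $X\subset S_d(t)$ have diameter at most $\rho_1$, and suppose (7) holds at each point of $X$. Split $X$ into boundedly many pieces $X_j$ on which $|e(x)-e_j|\le1/8$, for fixed unit vectors $e_j$.

If $x,y\in X_j$ and $|x-y|>2d$, neither point lies in the cone of the other, because both have depth at most $d$. The direction of $x-y$ is thus more than $1/8$ away from $\pm e_j$. So the projection $\pi_j$ onto $e_j^\perp$ satisfies
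$$
|\pi_j(x-y)|\ge|x-y|/10 .
$$
The part of $X_j$ above an $(n-1)$-ball of radius $d$ therefore has diameter at most $20d$. Hence $X$ is covered by $C(\rho_1/d)^{n-1}$ balls of radius $d$.

**Step 3: the region near the seed.** Put $R(x)=\int_0^tc(x,s)\,ds$. We use two facts.

(a) *If $x\in S_d(t)$, $0<\rho\le1/\Lambda$ and $R(x)\le\rho$, then $\operatorname{dist}(x,\partial K_0)<2\rho$.* Indeed, the path in (F1) meets $\partial K_0$, and (6) bounds its length.

(b) *If $4d\le\rho\le1/(8\Lambda)$ and $R(x_0)\ge\rho$, then $S_d(t)\cap B(x_0,15\rho)$ is covered by $C(\rho/d)^{n-1}$ balls of radius $d$.*

To prove (b), suppose some $y$ in this ball had $R(y)<3\rho/4$. Then (H) at $y$, with radius $8\rho$, would give $R(x_0)\le R(y)+8\xi_*\rho<\rho$, a contradiction. So each $x\in S_d(t)$ in the ball satisfies
$$
\int_0^{\tau(x)}c(x,s)\,ds\ge3\rho/4-d\ge\rho/2 .
$$
Now apply Steps 1 and 2, with $\rho_1=\rho/2$, to boundedly many pieces of the ball.

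Let $4d\le r\le1/(8\Lambda)$ and $X=S_d(t)\cap B(z,r)$. We show that $C(r/d)^{n-1}$ balls of radius $d$ cover $X$. If $R\ge r$ somewhere on $X$, this follows from (b). Assume then that $R<r$ on $X$.

By (a), the points of $X$ with $R\le4d$ lie within $8d$ of $\partial K_0$. Applying (P) to a maximal disjoint family of $d$-balls centred in $\partial K_0\cap B(z,3r)$ covers them as required.

For the remaining points, Vitali's lemma gives disjoint balls $B(x_i,3R_i)$, with $R_i=R(x_i)$, such that the balls $B(x_i,15R_i)$ cover them. By (a), each $B(x_i,3R_i)$ contains a ball of radius $R_i$ centred in $\partial K_0\cap B(z,3r)$. By (b) and (P), the number of $d$-balls needed is at most
$$
C\sum_i(R_i/d)^{n-1}\le C(r/d)^{n-1}.
$$

**Step 4: all scales.** If $d>r/4$ or $d>1/(32\Lambda)$, the trivial bound $C(r/d)^n$ suffices. In the remaining case with $r>1/(8\Lambda)$, cover $B(z,r)$ by $C(\Lambda r)^n$ balls of radius $1/(8\Lambda)$. This proves the covering bound.

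Letting $d\downarrow0$ gives (4). The covering bound also gives $|U_d(t)\cap B(z,r)|\le Cd\,r^{n-1}(1+\Lambda r)$, an estimate that is trivial for $r<d$. Summing these bounds over a grid of side $\sqrt h$ gives (5). ∎

A compact set with a uniform interior ball condition has an interior cone of fixed size at each boundary point. The projection argument of Step 2 places its boundary in finitely many Lipschitz graphs. Such a set therefore satisfies (P).

## 4. Relative oscillation of the temperature

Fix $\eta\in(0,1/8]$. In this section, constants depend on $n,\kappa,M,C_*,\eta$, but **not on $\Lambda$ or $T$**.

**Lemma 8.** *Let $\nu\ge0$ be a measure, let $0\le f\le M$, and put $F=G_v*(f\nu)$. Then*
$$
|F(x)-F(y)|\le Cv^{-1/4}|x-y|^{1/2}\,\|G_{2v}*\nu\|_\infty^{\eta}\,(F(x)+F(y))^{1-\eta}.
$$

*Proof.* Put $p=G_v(x-z)$, $p'=G_v(y-z)$, $\delta=|x-y|$ and $\zeta=\min(|x-z|,|y-z|)$. We have $|\log(p/p')|\le\delta(2\zeta+\delta)/(4v)$. It follows that
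$$
|p-p'|\le\min(1,\delta/\sqrt v)\,(1+\zeta/\sqrt v)\,(p+p').
$$
Integrate against $f\,d\nu$ and apply Hölder's inequality with exponents $1/\eta$ and $1/(1-\eta)$. To conclude, use $(1+|z|/\sqrt v)^{1/\eta}G_v(z)\le CG_{2v}(z)$ and $\min(1,a)\le\sqrt a$. ∎

**Lemma 9.** *Let $\sigma_t$ be nonnegative measures satisfying the first bound in (5). Let $0\le\theta\le M$ be continuous and satisfy*
$$
\theta(t)=G_t*\theta(0)-\kappa\int_0^tG_{t-s}*(\theta(s)\sigma_s)\,ds .
$$
*Then $\theta(t)\ge\frac12e^{-C\Lambda t}\,G_t*\theta(0)$, and*
$$
|\theta(x,t)-\theta(y,t)|\le C(\Lambda^{1/4}+t^{-1/4})|x-y|^{1/2}\big(\theta(x,t)+\theta(y,t)\big)^{1-\eta}. \tag{9}
$$

*Proof.* Choose $c_1>0$ with $\kappa C_*(\pi\sqrt{c_1}+c_1)\le1/2$. Put $h=\min(t,c_1/\Lambda)$, $s=t-h$ and $H=G_h*\theta(s)$. By the semigroup property,
$$
\theta(t)=H-\kappa\int_0^hF_u\,du,\qquad F_u=G_{h-u}*(\theta(s+u)\sigma_{s+u}).
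$$
Since $\theta\ge0$, we also have $\theta(s+u)\le G_u*\theta(s)$. Combine this with (5) and the identity
$$
G_{h-u}(x-z)\,G_u(z-y)=G_h(x-y)\,G_{u(h-u)/h}\Big(z-\frac{ux+(h-u)y}{h}\Big).
$$
The result is the pointwise bound
$$
F_u\le C_*k(u)H,\qquad k(u)=\Big(\frac{u(h-u)}h\Big)^{-1/2}+\Lambda .
$$
Since $\int_0^hk=\pi\sqrt h+\Lambda h$, we obtain $H/2\le\theta(t)\le H$. Iteration gives the lower bound.

Next apply Lemma 8 to $H$, with Lebesgue measure, and to each $F_u$. Note that $G_{2(h-u)}*\sigma_{s+u}\le C_*k(u)$. We get
$$
|\theta(x,t)-\theta(y,t)|\le C|x-y|^{1/2}(H(x)+H(y))^{1-\eta}\Big(h^{-1/4}+\int_0^h(h-u)^{-1/4}k(u)\,du\Big).
$$
The integral is at most $Ch^{-1/4}(\sqrt h+\Lambda h)\le Ch^{-1/4}$. Using $H\le2\theta(t)$ gives (9). ∎

The next lemma closes the loop: for large $\Lambda$, estimate (9) implies (H) with the *same* $\Lambda$.

**Lemma 10.** *Suppose a speed $c\le M$ satisfies, for some $\varepsilon\ge0$,*
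$$
|c(x,t)-c(y,t)|\le C_1(\Lambda^{1/4}+|t-\varepsilon|^{-1/4})|x-y|^{1/2}\big(c(x,t)+c(y,t)\big)^{1-\eta}. \tag{10}
$$
*There is $C_2=C_2(C_1,M,\eta)\ge1$ such that (H) holds with $\beta=1/6$ whenever*
$$
\Lambda\ge C_2(1+T)^{4\eta/(1-4\eta)}. \tag{11}
$$

*Proof.* Let $x,\rho,I$ satisfy the premise of (H), and let $O$ be the integral of the oscillation. Put $c^+(s)=\max_{\overline B(x,2\rho)}c(\cdot,s)$. Then $\int_Ic^+\le\rho+O$.

The function $\ell(s)=|s-\varepsilon|^{-1/4}\mathbf 1_{|s-\varepsilon|<1}$ has $L^3$ norm at most $2$. By (10), Hölder's inequality and $c^+\le M$,
$$
O\le C\rho^{1/2}\int_I(\Lambda^{1/4}+\ell)(c^+)^{1-\eta}\le C\rho^{1/2}\Big(\Lambda^{1/4}T^\eta(\rho+O)^{1-\eta}+(\rho+O)^{2/3}\Big).
$$
Hence $O\le q(\rho+O)$, where
$$
q=C\big(\Lambda^{1/4}T^\eta\rho^{1/2-\eta}+\rho^{1/6}\big)\le C\big(T^\eta\Lambda^{\eta-1/4}+\Lambda^{-1/6}\big)(\Lambda\rho)^{1/6}.
$$
For $C_2$ large, (11) gives $q\le\xi_\rho/2$. Then $O\le2q\rho\le\xi_\rho\rho$. ∎

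## 5. Existence

If $\theta_0=0$ a.e., take $\theta=0$ and $K(t)=K_0$. This solution satisfies (R) and (H) trivially.

Otherwise, fix $T$. Let $C_1$ dominate the constants in Lemmas 8 and 9, and define $\Lambda$ by equality in (11).

**The scheme.** For $\varepsilon\in(0,1)$, set $\theta^\varepsilon(t)=G_\varepsilon*\theta_0>0$ for $t\le0$. Let $K^\varepsilon$ be the reachable set for the delayed speed
$$
c^\varepsilon(x,t)=\theta^\varepsilon(x,t-\varepsilon),
$$
and let $\sigma^\varepsilon_t$ be its surface measures. Define $\theta^\varepsilon$ for $t>0$ by
$$
\theta^\varepsilon(t)=G_{t+\varepsilon}*\theta_0-\kappa\int_0^tG_{t-s}*\big((\theta^\varepsilon(s))^+\sigma_s^\varepsilon\big)\,ds. \tag{12}
$$
The geometry is delayed, but the heat release is implicit in $\theta^\varepsilon$. This preserves all the entropy inequalities.

We construct the scheme by induction on the intervals $[0,T_k]$, where $T_k=\min(k\varepsilon,T)$. The induction hypothesis is that $c^\varepsilon$ is continuous on $[0,T_k]$, satisfies $0<c^\varepsilon\le M$, and obeys (10). For $k=1$ this follows from Lemma 8.

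Under this hypothesis, Lemma 10 and Proposition 7 give (5) on $[0,T_k]$. By Lemma 5, the right side of (12) maps bounded continuous functions to bounded continuous functions. It is a contraction for the norm $\sup_te^{-\lambda t}\|\cdot\|_\infty$ when $\lambda$ is large. So (12) has a unique solution on $[0,T_k]$, and this solution extends the previous one.

Lemma 3 gives $0\le\theta^\varepsilon\le M$. Lemma 9 then gives positivity and (9) on $[0,T_k]$. These imply the induction hypothesis on $[0,T_{k+1}]$.

**Convergence of the temperatures.** By Lemma 5, (R) holds uniformly in $\varepsilon$. Along a subsequence, $\theta^\varepsilon$ and $c^\varepsilon$ converge locally uniformly on $\mathbb R^n\times(0,T]$ to the same function $\theta$. The limit satisfies (R), (9) and $\theta\le M$, and it is positive by the lower bound in Lemma 9. Also $|\theta(t)-G_t*\theta_0|\le C\sqrt t$, so the initial value is attained.

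**Convergence of the sets.** Let $K$ be the reachable set for the speed $\theta$. If $x\in K^\varepsilon(t)$ along a subsequence, compactness of the paths gives $x\in K(t)$.

Conversely, let $\tau(x)<t$. Lemma 6(b), with $d_0=0$, gives a track and a $\theta$-clock with $a(0)=0$ and $a(t)>L$. By (R) and Osgood's criterion, this is the only $\theta$-clock on that track starting at $0$. The $c^\varepsilon$-clocks of Lemma 6(a) therefore converge to it. Hence $x\in K^\varepsilon(t)$ for small $\varepsilon$.

Thus $\chi^\varepsilon\to\chi$ off the graph of $\tau$, and so almost everywhere.

**The limit equation.** By Lemma 4 and (12),
$$
\partial_t(\theta^\varepsilon+\kappa\chi^\varepsilon)-\Delta\theta^\varepsilon=\kappa(c^\varepsilon-\theta^\varepsilon)\,\sigma_t^\varepsilon\,dt .
$$
The right side tends to zero in distributions, by (4). So $(\theta,K)$ is a weak solution.

By (9) and Lemma 10, its speed satisfies (H). Hence (4) and (5) hold for $K$.

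## 6. Uniqueness and stability

**Proposition 11.** *Let $\kappa\in\mathbb R$, and let $(\theta,K)$ and $(\tilde\theta,\tilde K)$ be weak solutions whose data satisfy (2). Assume:*

* *$g$ is $C^{1,1}$ on a compact interval containing the ranges of $\theta$ and $\tilde\theta$;*
* *$\theta$ satisfies (R), and $K$ satisfies (5);*
* *either $g$ is affine on that interval, or $\tilde\theta$ also satisfies (R).*

*Then there are $C,\alpha>0$, depending only on $n,\kappa,T$ and the bounds in these hypotheses, such that*
$$
\operatorname{dist}_H(K(t),\tilde K(t))+\sqrt h\,\|G_h*(\theta-\tilde\theta)(t)\|_\infty\le Cd_0^\alpha\qquad(t\le T,\ 0<h\le1).
$$

*Proof.* Write $c=g(\theta)$, $\tilde c=g(\tilde\theta)$, $w=\theta-\tilde\theta$ and $f=\chi-\tilde\chi$. Let $\bar c$ bound both speeds. Define
$$
D(t)=\sup|a(s)-\tilde a(s)|.
$$
The supremum is over $s\le t$, all tracks $P$, and all $c$-clocks $a$ and $\tilde c$-clocks $\tilde a$ on $P$ with $|a(0)-\tilde a(0)|\le d_0$. The function $D$ is nondecreasing, and $d_0\le D(t)\le d_0+\bar ct$.

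**Step 1: $D$ controls the sets.** Let $x\in K(t)$. Apply Lemma 6(b) to $K$ with $F=\tilde K_0$, and then Lemma 6(a) to $\tilde K$ on the same track. We obtain
$$
P(\tilde a(t))\in\tilde K(t),\qquad\tilde a(t)\ge L+\operatorname{dep}(x,t)-D(t).
$$
Thus $\operatorname{dist}(x,\tilde K(t))\le D(t)$. Moreover, $x\in\tilde K(t)$ if $\operatorname{dep}(x,t)\ge D(t)$. Exchanging the two solutions gives
$$
\operatorname{dist}_H(K(t),\tilde K(t))\le D(t). \tag{13}
$$

A point of $K(t)\setminus\tilde K(t)$ therefore lies in $S_{D(t)}(t)$ or in $K_0\setminus\tilde K_0$. A point of $\tilde K(t)\setminus K(t)$ lies within $D(t)$ of $\partial K(t)$. Hence
$$
K(t)\triangle\tilde K(t)\subset U_{D(t)}(t)\cup U_{d_0}(0).
$$
By (5),
$$
G_h*|f(t)|\le C\min\big(1,D(t)/\sqrt h\big)\qquad(0<h\le2T+2). \tag{14}
$$
No regularity of $\tilde K$ has been used.

**Step 2: the speed difference along a curve.** We claim that every $\bar c$-Lipschitz curve $\gamma$ satisfies
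$$
\Big|\int_0^t(c-\tilde c)(\gamma(s),s)\,ds\Big|\le Cd_0+C\int_0^t\frac{D(u)}{\sqrt{t-u}}\,du+C\int_0^t\frac{\omega(D(u))}{\sqrt u}\,du. \tag{15}
$$

The integrand on the left equals $b(s)\,w(\gamma(s),s)$, where
$$
b(s)=\int_0^1g'\big((\tilde\theta+\lambda w)(\gamma(s),s)\big)\,d\lambda .
$$
Under either alternative in the hypotheses,
$$
|b|\le C,\qquad|b(s)-b(u)|\le Cu^{-1/2}\sqrt{s-u}\quad(u<s). \tag{16}
$$

The enthalpy difference solves $(\partial_t-\Delta)(w+\kappa f)=-\kappa\Delta f$. Put $F_h(\cdot,u)=\partial_hG_h*f(u)$. Testing with the heat kernel gives, for $0<\varepsilon\le1$,
$$
G_\varepsilon*w(s)=G_{s+\varepsilon}*(w(0)+\kappa f(0))-\kappa\,G_\varepsilon*f(s)-\kappa\int_0^sF_{s-u+\varepsilon}(\cdot,u)\,du. \tag{17}
$$
Evaluate at $\gamma(s)$, multiply by $b(s)$, and integrate over $(0,t)$. By (2) and (14), the first term contributes at most $Cd_0$. By Fubini's theorem, the other two contribute $-\kappa\int_0^tJ(u)\,du$, where
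$$
J(u)=b(u)\,(G_\varepsilon*f(u))(\gamma(u))+\int_u^tb(s)\,F_{s-u+\varepsilon}(\gamma(s),u)\,ds .
$$

If $b$ and $\gamma$ are frozen at time $u$, the integrand is an exact derivative in $s$. Writing $h=s-u+\varepsilon$, we therefore have
$$
J(u)=b(u)\,(G_{t-u+\varepsilon}*f(u))(\gamma(u))+\int_u^t\big[b(s)F_h(\gamma(s),u)-b(u)F_h(\gamma(u),u)\big]\,ds .
$$
By (14), the first term is at most $CD(u)/\sqrt{t-u}$ in absolute value.

For the second term, put $m=\min(1,D(u)/\sqrt h)$. By (3) and (14),
$$
|F_h(\cdot,u)|\le Ch^{-1}m,\qquad|\nabla F_h(\cdot,u)|\le Ch^{-3/2}m .
$$
By (16) and $|\gamma(s)-\gamma(u)|\le\bar ch$, the bracket is bounded by $Cu^{-1/2}h^{-1/2}m$. Its integral is thus bounded by
$$
Cu^{-1/2}\int_0^{T+1}\min\big(h^{-1/2},D(u)/h\big)\,dh\le Cu^{-1/2}\omega(D(u)).
$$
All these bounds are uniform in $\varepsilon$. Since $w$ is bounded and continuous, letting $\varepsilon\downarrow0$ proves (15).

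**Step 3: Osgood's argument.** For two clocks on the same track,
$$
(a-\tilde a)'=\big[c(P(a),s)-c(P(\tilde a),s)\big]+(c-\tilde c)(P(\tilde a),s).
$$
By (R), the bracket is bounded by $Cs^{-1/2}\omega(D(s))$. Apply (15) to $\gamma=P\circ\tilde a$. The right side of (15) is nondecreasing in $t$, so
$$
D(t)\le Z(t)+C\int_0^t\frac{D(u)}{\sqrt{t-u}}\,du,\qquad Z(t)=Cd_0+C\int_0^t\frac{\omega(D(u))}{\sqrt u}\,du .
$$

Choose $\lambda$ with $C\sqrt{\pi/\lambda}\le1/2$. Then $\sup_{s\le t}e^{-\lambda s}D(s)\le2Z(t)$, and hence $D\le CZ$. It follows that $Z'\le Ct^{-1/2}\omega(Z)$. As long as $Z\le1$, Osgood's lemma gives
$$
Z(t)\le e\,(Cd_0)^{\exp(-2C\sqrt t)}.
$$
In particular, $Z\equiv0$ if $d_0=0$.

Thus $D(T)\le Cd_0^\alpha$ for small $d_0$. For the remaining $d_0\le1$, this follows from $D\le1+\bar cT$. Finally, (14) and (17) give $\|G_h*w(t)\|_\infty\le CD(t)/\sqrt h$. Together with (13), this completes the proof. ∎

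**Proof of Theorem 1.** Section 5 constructs a solution satisfying (R), (4) and (5). By Lemma 3, any competitor takes values in $[0,\|\tilde\theta_0\|_\infty]$, where $g$ is affine. Proposition 11 gives (iv), and with $d_0=0$ it gives uniqueness. In particular, the solution does not depend on the choices of $T$ and $\eta$.

Part (i) was proved in Section 5, and (iii) is Lemma 3. Part (ii) follows from Lemma 4, (4) and (11), on taking $T=t$ and $4\eta/(1-4\eta)\le p$. ∎

## 7. The polymer crystal growth model

The hypotheses of [5] are as follows.

* $\kappa\in\mathbb R$, and $g$ is Lipschitz with $0<A_1\le g\le A_2$.
* $\theta_0$ is bounded and Lipschitz.
* $u_0$ is Lipschitz, $\{u_0=0\}=\partial\{u_0>0\}$, and $K_0=\{u_0\ge0\}$ is a compact union of closed balls of a fixed radius $r_0>0$.

A solution in the sense of [5, Definition 1.1] is a bounded, uniformly continuous pair $(u,\theta)$ on $\mathbb R^n\times[0,T]$ with these initial values. It must satisfy $\int_0^T\mathcal H^{n-1}(\{u(t)=0\})\,dt<\infty$ and
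$$
u_t=g(\theta)|\nabla u|,\qquad\partial_t\theta-\Delta\theta+\kappa\,g(\theta)\,\mathcal H^{n-1}\llcorner\{u(t)=0\}=0,
$$
in the viscosity and distributional senses respectively.

**Proof of Theorem 2.** We show that every such solution meets the hypotheses of Proposition 11. Put $c=g(\theta)$ and $K(t)=\{u(t)\ge0\}$.

**Step 1: $(\theta,K)$ is a weak solution.** For $s<t$ and $\lambda\in(0,1)$, we have
$$
\sup_{\lambda c\text{-paths}}u(\gamma(s),s)\le u(x,t)\le\max_{c\text{-paths}}u(\gamma(s),s), \tag{18}
$$
where the paths are defined on $[s,t]$ and end at $x$.

To see this, choose Lipschitz speeds with $\lambda c\le c^-\le c\le c_k^+$ and $c_k^+\to c$ uniformly. Then $u$ is a supersolution for $c^-$ and a subsolution for $c_k^+$. For a bounded positive Lipschitz speed, comparison holds, and the solution is the maximum of the initial values over admissible paths. These facts are classical; see [5, Proposition 2.2 and its proof]. They give the first inequality directly, and the second by compactness of paths as $k\to\infty$.

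The first inequality in (18) gives (F2). Iterating the second along finer and finer partitions, and passing to a limit of paths, gives (F1).

For $t>0$, continuity gives $\{\tau=t\}\subset\{u(t)=0\}$. Suppose that $u(x,t)=0$ and $\tau(x)<t$. For each $t'\in(\tau(x),t)$ and all $y$ near $x$, (18) gives
$$
0\le u(x,\tau(x))\le u(y,t')\le u(x,t)=0 .
$$
Then $\{u(t')=0\}$ contains a ball for an interval of times, contradicting the finiteness of the integrated area. Hence $\{u(t)=0\}=\{\tau=t\}$. By Lemma 4, the surface term is $\kappa\partial_t\chi$.

**Step 2: $\theta$ is Hölder continuous in space.** Fix $t$ and a small $r$, and let
$$
Y=\{x:\tau(x)>0,\ t-r^2\le\tau(x)\le t\}.
$$
Let $x\in Y$ and $2r^2\le s\le r_0/A_1$. We claim that $B(x,2A_2s)$ contains a ball of radius $A_1s/2$ disjoint from $Y$.

Take the path $\gamma$ of (F1) on $[0,\tau(x)]$. If $\tau(x)\ge s$, centre the ball at $\gamma(\tau(x)-s)$. By (F2), its points have arrival time less than $\tau(x)-s/2\le t-r^2$. If $\tau(x)<s$, take a ball of that radius inside $K_0$ whose closure contains $\gamma(0)$. This proves the claim.

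Consequently there are a large odd integer $m$ and constants $C,\ell_0>0$ with the following property. When a cube of side $\ell\in[Cr^2,\ell_0]$ is divided into $m^n$ equal subcubes, one of them misses $Y$. Indeed, either the central subcube misses $Y$, or we apply the claim at one of its points with $s=\ell/(8A_2)$.

Iterating from scale $r$ down to scale $Cr^2$ gives
$$
|Y\cap B(z,r)|\le Cr^{n+\beta} \tag{19}
$$
for some $\beta\in(0,1)$ independent of $z,t,r$. After increasing $C$, this holds for all $r\le\sqrt T$.

The heat potential of $\partial_t\chi$ is
$$
N(x,t)=\int_{\{0<\tau<t\}}G_{t-\tau(y)}(x-y)\,dy .
$$
Split it into the parts where $h/2<t-\tau(y)\le h$, with $h=2^{-k}t$. By (3) and (19), each part is bounded by $Ch^{\beta/2}$ and has gradient bounded by $Ch^{(\beta-1)/2}$. Summing gives
$$
|N|\le Ct^{\beta/2},\qquad|N(x,t)-N(y,t)|\le C|x-y|^\beta .
$$
Uniqueness for bounded solutions of the heat equation gives $\theta=G_t*\theta_0-\kappa N$. Thus $c$ is $\beta$-Hölder in $x$, uniformly in $t$.

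**Step 3: conclusion.** If $\int_Ic(x,s)\,ds\le\rho$, then $|I|\le\rho/A_1$. The integral of the oscillation in (H) is therefore at most $C\rho^{1+\beta}$, so (H) holds for large $\Lambda$. The seed satisfies (P), as noted at the end of Section 3.

Proposition 7 now gives (5), and Lemmas 4 and 5 give (R). This holds for every solution. By Proposition 11 with $d_0=0$, any two solutions have the same $\theta$ and the same $K$.

Finally, $\theta_0$ is Lipschitz, so Lemma 5 gives $|c(x,t)-c(y,t)|\le C\omega(|x-y|)$. Write a $c$-path as $\gamma'=c(\gamma,s)e(s)$ with $|e|\le1$. By Osgood's lemma, the solutions of $\gamma_\lambda'=\lambda c(\gamma_\lambda,s)e(s)$ with the same endpoint converge to $\gamma$ as $\lambda\uparrow1$. The two bounds in (18), with $s=0$, therefore agree in the limit. Hence $u$ is determined by $u_0$ and $\theta$. ∎
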